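# Entropy is dissipated only on shocks: scalar conservation laws in up to four space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entropy dissipation of a bounded entropy solution of a nondegenerate scalar conservation law in $d\le4$ space dimensions is concentrated on its rectifiable shock set. This settles the concentration conjecture of De Lellis, Otto and Westdickenberg in these dimensions; it was known only for $d=1$. In every dimension we prove that the dissipation measure has exact dimension $d$ in space-time. We also show that the corresponding statement for weak solutions with finite entropy production is false for every $d\ge2$.

## 1. Introduction

Let $n=d+1$, let $\Omega\subset\mathbb R^n$ be open, and let $F\in C^\infty(\mathbb R;\mathbb R^d)$. Write $x=(t,x')$, $f(v)=(v,F(v))$ and $a=f'$. The conservation law $\partial_tu+\operatorname{div}_{x'}F(u)=0$ becomes $\operatorname{div}f(u)=0$. For a bounded weak solution and $k\in\mathbb R$, define the distribution

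$$m_k(\phi)=\int \mathbf 1_{\{u>k\}}\,(f(u)-f(k))\cdot\nabla\phi\,dx. \tag{1.1}$$

If $q'=\eta'a$, then

$$\operatorname{div}q(u)=-\int\eta''(k)\,m_k\,dk. \tag{1.2}$$

We call $u$ an *entropy solution* if $m_k\ge0$ for all $k$. Its *dissipation measure* is then $\nu=\int m_k\,dk$. We call $u$ a *finite-entropy solution* if $\operatorname{div}q(u)$ is a locally finite signed measure for every convex $\eta$.

Chen, Torres and Ziemer [CTZ, §11] apply their Gauss–Green theorem to the fields $q(u)$ in order to capture the entropy dissipated by shock waves, without assuming $u\in BV$. This raises a basic question: do shocks account for the whole measure $\operatorname{div}q(u)$?

We assume throughout that

$$W(v):=\det\big(a(v),a'(v),\dots,a^{(d)}(v)\big)\ne0\quad\text{for a.e. }v. \tag{W}$$

This holds for the multidimensional Burgers flux $F(v)=(v^2/2,\dots,v^{d+1}/(d+1))$. More generally, it holds for every smooth flux satisfying the Lions–Perthame–Tadmor condition $|\{v:|\xi\cdot a(v)|<\delta\}|\le C\delta^\alpha$ for $|\xi|=1$. Indeed, every $\xi\cdot a$ then has only zeros of finite order, and hence so does $W$. Condition (W) implies that $|\{\xi\cdot a=0\}|=0$ for $\xi\neq0$, which is the hypothesis of the following local result.

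**Theorem** (De Lellis–Otto–Westdickenberg [DOW]). *Let $u$ be a bounded finite-entropy solution. There is a $d$-rectifiable set $J$ outside which $u$ has vanishing mean oscillation at every point. At $\mathcal H^d$-a.e. point of $J$, with normal $\mathbf n$, $u$ has one-sided traces $u^\pm$. The restriction of $\operatorname{div}q(u)$ to $J$ is $(q(u^+)-q(u^-))\cdot\mathbf n\,\mathcal H^d\llcorner J$.*

The *concentration conjecture* says that there is no entropy production outside $J$; see [DOW, COW, Si]. For $BV$ solutions it follows from Vol'pert's chain rule, but entropy solutions need not be $BV$. The best previous results are as follows.

- For $d=1$ the conjecture holds for entropy solutions [DR, BM] and, for nonlinear fluxes, for finite-entropy solutions [M1, AMT].
- For $d\ge2$, continuous entropy solutions do not dissipate [BBM, Si].
- Silvestre [Si] proved that entropy solutions are continuous at every point outside $J$, and that $\nu$ vanishes outside the closure $\overline J$. However, $J$ can be dense [GJ].

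The multidimensional problem is recorded as open in [AMT]. We prove three theorems.

**Theorem A.** *Assume (W) and $d\le4$. For every bounded entropy solution, $\nu(\Omega\setminus J)=0$. Hence, for every $C^2$ entropy,*

$$\operatorname{div}q(u)=(q(u^+)-q(u^-))\cdot\mathbf n\;\mathcal H^d\llcorner J .$$

*Moreover, $m_v(\Omega\setminus J)=0$ for every level $v$ with $W(v)\ne0$.*

Together with [CTZ, Theorem 5.2], this shows that the entropy flux through the boundary of any set of finite perimeter equals the production of the shocks in its measure-theoretic interior.

**Theorem B.** *Assume (W), with $d$ arbitrary. For every bounded entropy solution,*

$$\lim_{r\to0}\frac{\log\nu(B_r(x))}{\log r}=d\quad\text{for $\nu$-a.e. }x.$$

*In particular, $\nu$ is carried by a set of Hausdorff dimension at most $d$ and has no absolutely continuous part.*

**Theorem C.** *For every $d\ge2$, the multidimensional Burgers equation has a bounded finite-entropy weak solution with the following property. For every $C^2$ entropy with $\eta''>0$, the measure $\operatorname{div}q(u)$ is not concentrated on any set of $\sigma$-finite $\mathcal H^d$ measure.*

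We do not know whether Theorem A holds for $d\ge5$.

**Idea of the proofs.** Kruzhkov's doubling of variables shows that $u$ rarely takes values at which it dissipates nearby. So at small scales the distribution of $u$ has a gap around a dissipating level. Gaps slow down the decay of the oscillation, which gives Theorem B.

Inside a gap, the dissipation is approximately $c+\xi\cdot f(k)$ as a function of the level $k$. A gap can shrink appreciably only at an approximate double zero of this function, and such zeros persist at all smaller scales. At a continuity point the gap must close from both sides. This forces three double zeros, which is too many when $d\le4$.

## 2. Preliminaries

In Sections 2–4, $u$ is a bounded entropy solution. A *continuity point* is a point at which the essential oscillation of $u$ tends to zero. Formula (1.1) gives the following facts.

- **(P1)** The function $k\mapsto m_k(\phi)$ is Lipschitz with constant $C\|\nabla\phi\|_{L^1}$, and $\partial_km_k=a(k)\cdot\nabla\mathbf 1_{\{u>k\}}$. Also $m_k(B_r(x))\le Cr^d$ whenever $B_{2r}(x)\subset\Omega$.
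- **(P2)** The measure $m_k$ vanishes on any open set on which $u\le k$ a.e., or on which $u\ge k$ a.e.

We say that $a$ is *$\Lambda$-regular* on a compact interval $I\subset[-\Lambda,\Lambda]$ if $\|a\|_{C^n(I)}\le\Lambda$ and $|W|\ge1/\Lambda$ on $I$. The next two lemmas are versions of results in [LPT] and [Si]. We include short proofs because we need uniformity in the flux.

**Lemma 2.1.** *There is $s=s(d)\in(0,1)$ with the following property. If $u:B_1\to I$, $a$ is $\Lambda$-regular on $I$, and $\rho<1$, then*

$$\|u(\cdot+h)-u\|_{L^1(B_\rho)}\le C(\Lambda,\rho)|h|^s\quad\text{for }|h|\le(1-\rho)/2.$$

*Proof.* Let $\phi$ be a cutoff, $g=\phi\mathbf 1_{\{u>k\}}$, and $U=\int_Ig\,dk=\phi\,(u-\min I)$. Then

$$a\cdot\nabla g=\partial_k(\phi m_k)+\mathbf 1_{\{u>k\}}\,a\cdot\nabla\phi .$$

Split the Littlewood–Paley piece of $g$ at frequency $R\ge1$ by a smooth cutoff to the region $|a(k)\cdot\xi|\le\delta R$.

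For unit $\xi$ we have the standard sublevel estimate $|\{k\in I:|a(k)\cdot\xi|\le\delta\}|\le C\delta^{1/d}$; see [Si, §2]. By Cauchy–Schwarz and Plancherel, the first part contributes at most $C\delta^{1/(2d)}$ to $U$ in $L^2$.

On the other part, divide the equation by $ia(k)\cdot\xi$. The resulting multiplier and its $k$-derivative have kernels of $L^1$ norm at most $C\delta^{-n-3}/R$. Integrate by parts in $k$; there are no boundary terms, by (P2). This part contributes at most $C\delta^{-n-3}/R$ in $L^1$.

Take $\delta=R^{-1/(2n+6)}$ and sum over dyadic $R$. ∎

**Lemma 2.2.** *Let $|u|\le\Lambda$ and $\|a\|_{C^1[-\Lambda,\Lambda]}\le\Lambda$, and let $a$ be $\Lambda$-regular on $[k,l]$. There is $\varepsilon=\varepsilon(d,\Lambda,l-k)>0$ such that:*

- *if $|\{u>k\}\cap B_r|\le\varepsilon r^n$, then $u\le l$ a.e. in $B_{r/2}$;*
- *if $|\{u<l\}\cap B_r|\le\varepsilon r^n$, then $u\ge k$ a.e. in $B_{r/2}$.*

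*Proof.* As in [SS], we use Serre's inequality [Se]. For compactly supported, symmetric, positive semidefinite matrix fields $T$ on $\mathbb R^n$, it states that

$$\int(\det T)^{1/(n-1)}\le C_n\|\operatorname{Div}T\|_{\mathcal M}^{n/(n-1)}.$$

By symmetry and scaling, it suffices to prove the first assertion with $r=1$. Put

$$k_j=l-2^{-j}(l-k),\qquad \rho_j=\tfrac12+2^{-j-1},\qquad Y_j=|\{u>k_j\}\cap B_{\rho_j}|,$$

$$T_j=\int_{k_j}^{\max(u,k_j)}(w-k_j)\,a(w)\otimes a(w)\,dw .$$

Taylor's formula and the lower bound on $|W|$ give $T_j\ge c\,(k_{j+1}-k_j)^{2n}\,\mathrm{Id}$ on $\{u>k_{j+1}\}$. By (1.2), $|\operatorname{Div}T_j|\le C\int_{k_j}^\Lambda m_w\,dw$. By (1.1), the mass of this measure in the ball of radius $(\rho_j+\rho_{j+1})/2$ is at most $C2^jY_j$.

Serre's inequality, applied to $T_j$ times a cutoff, gives $Y_{j+1}\le C^{j+1}Y_j^{n/(n-1)}$. Thus $Y_j\to0$ if $Y_0$ is small. ∎

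As in [Si], it follows that **every point outside $J$ is a continuity point**. Indeed, suppose the essential lower and upper limits of $u$ at $x$ differ. Between them choose $k_1<l_1<k_2<l_2$ with $W\ne0$ on both intervals $[k_i,l_i]$. By Lemma 2.2, the sets $\{u<l_1\}$ and $\{u>k_2\}$ both have positive lower density at $x$. This excludes vanishing mean oscillation.

Put $a_*(w)=(1,w,\dots,w^d)$ and $D_\lambda=\operatorname{diag}(1,\lambda,\dots,\lambda^d)$.

**Lemma 2.3.** *There are $\theta\in(0,\frac12)$ and $\varepsilon_0>0$, depending only on $d$, with the following property. Suppose that $|u|\le1$ in $B_1$, that $0$ is a continuity point with value $0$, and that*

$$\|a-a_*\|_{C^n[-1,1]}\le\varepsilon_0,\qquad \nu(B_1)\le\varepsilon_0 .$$

*Then $|u|\le\theta$ a.e. in $\theta D_\theta B_1$.*

*Proof.* We connect points by chains of characteristics, as in [M2]. Fix $\frac34>s_1>\dots>s_n>\frac14$ and put $w_i=\theta s_i$. The vectors $a_*(s_i)$ form a basis, and $a_*(w_i)=D_\theta a_*(s_i)$. So we can fix $\theta$ such that every $y\in2\theta D_\theta B_1$ has the form

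$$y=\sum t_ia_*(w_i),\qquad\sum|t_ia_*(w_i)|<\tfrac14,$$

and such that this remains true after a small change of the $s_i$.

Suppose the conclusion fails for a sequence $u_j$ with $\varepsilon_0\to0$. By symmetry we may assume that there are Lebesgue points $y_j\in\theta D_\theta B_1$ with $u_j(y_j)>\theta$. By Lemma 2.1 we may assume $u_j\to u_\infty$ in $L^1_{\rm loc}(B_1)$ and $y_j\to y_\infty$. By Lemma 2.2, for every small $r$ the sets

$$\{u_\infty\ge3\theta/4\}\cap B_r(y_\infty)\quad\text{and}\quad\{u_\infty\le\theta/4\}\cap B_r(0) \tag{2.1}$$

have positive measure.

The limit has no dissipation, so $a_*(w)\cdot\nabla\mathbf 1_{\{u_\infty>w\}}=0$ for a.e. $w$. We may assume that this holds at $w_1,\dots,w_n$. Move successively in the directions $a_*(w_1),\dots,a_*(w_n)$. For every $y\in2\theta D_\theta B_1$ and a.e. $z\in B_{1/4}$ we obtain

$$u_\infty(z+y)>w_1\ \Longrightarrow\ u_\infty(z)>w_n .$$

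By Fubini's theorem this contradicts (2.1) for small $r$. ∎

## 3. Gaps and the dimension of the dissipation

In Sections 3 and 4, fix a level $v$ with $W(v)\neq0$. By (P2), a continuity point in the support of $m_v$ has value $v$. Such points are covered by countably many balls $B$ for which $4B\Subset\Omega$ and $u|_{4B}$ takes values in a compact interval where $W\ne0$. Fix one such ball.

The following estimate is Kruzhkov's doubling argument [K] with the dissipation terms retained. A qualitative version appears in Perthame's uniqueness proof [P].

**Lemma 3.1.** *For every sufficiently small ellipsoid $E$ centred at $0$,*

$$\frac1{|E|}\int_{2B}m_{u(y)}(y+E)\,dy\le C(\operatorname{diam}E)^s .$$

*The constant does not depend on the shape of $E$.*

*Proof.* The function $H(p,k)=\operatorname{sgn}(p-k)(f(p)-f(k))$ is symmetric, and $-\operatorname{div}H(u,k)=2m_k$. Choose $0\le\phi\in C_c^\infty(3B)$ equal to $1$ on $\frac52B$. Choose $0\le\rho\in C_c^\infty(2E)$ with $\rho=1/|E|$ on $E$ and $\int\rho\le2^n$.

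Test with $\Psi(x,y)=\phi(x)\rho(x-y)$ in each variable and add. This gives

$$2\iint\Psi\,dm_{u(y)}(x)\,dy+2\iint\Psi\,dm_{u(x)}(y)\,dx=\iint\rho(x-y)\,H(u(x),u(y))\cdot\nabla\phi(x)\,dx\,dy .$$

Both terms on the left are nonnegative. By Lemma 2.1, the right side is at most $C(\operatorname{diam}E)^s$. ∎

**Proposition 3.2.** *For $m_v$-a.e. continuity point $x\in B$, as $r\to0$,*

$$m_v(B_r(x))=r^{d+o(1)}, \tag{3.1}$$

$$\int_{B_r(x)}m_{u(y)}(B_r(x))\,dy=O(r^{n+d+s/2}). \tag{3.2}$$

*Proof.* **Step 1: typical points.** Let $A$ be the matrix with columns $a^{(h)}(v)/h!$, $0\le h\le d$. For integers $0\le i\le j$ put

$$\lambda=\theta^i,\qquad\tau=\theta^j,\qquad E=E_{ij}=\tau AD_\lambda B_1 .$$

Cover $B$ by sets $z_h+E/4$, with $z_h\in B$, such that the sets $z_h+2E$ have overlap bounded in terms of $n$. If $x\in z_h+E/4$, then $z_h+E/4\subset x+E/2$ and $x+E\subset z_h+2E$. So for any nonnegative increasing set function $\Phi$,

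$$\int_B\frac{\Phi(x+E)}{m_v(x+E/2)}\,dm_v(x)\le\sum_h\Phi(z_h+2E).$$

We apply this to

$$\Phi_1(T)=|T|,\qquad\Phi_2(T)=\frac1\lambda\int_{v-\lambda}^{v+\lambda}m_k(T)\,dk,\qquad\Phi_3(T)=\frac1{|E|}\int_Tm_{u(y)}(T)\,dy .$$

The sum is at most $C$ for $\Phi_1$ and $\Phi_2$. For $\Phi_3$ it is at most $C\tau^s$, by Lemma 3.1 applied to $4E$.

Now use Markov's inequality and the Borel–Cantelli lemma. For $m_v$-a.e. $x\in B$, all large $j$ and all $0\le i\le j$,

$$\Phi_1(x+E),\ \Phi_2(x+E)\le j^3\,m_v(x+E/2),\qquad\Phi_3(x+E)\le\tau^{s/2}\,m_v(x+E/2). \tag{3.3}$$

The last inequality with $i=0$, together with (P1), gives (3.2). Fix a continuity point $x$ with value $v$ that satisfies (3.3).

**Step 2: rescaling.** We use the anisotropic scaling of [Si]. The function

$$\tilde u(z)=\lambda^{-1}\big(u(x+\tau AD_\lambda z)-v\big)$$

is an entropy solution for $\tilde a(w)=D_\lambda^{-1}A^{-1}a(v+\lambda w)$. By Taylor's formula, $\|\tilde a-a_*\|_{C^n[-1,1]}\le C\lambda$. Its dissipation measures are

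$$\tilde m_w(T)=\frac{\tau|B_1|}{\lambda|E|}\,m_{v+\lambda w}(x+\tau AD_\lambda T).$$

With $\Theta_{ij}=\tilde m_0(B_{1/2})$, the inequalities (3.3) become

$$\Theta_{ij}\ge|B_1|\,j^{-3}\,\tau/\lambda, \tag{3.4}$$

$$\int_{-1}^1\tilde m_w(B_1)\,dw\le j^3\Theta_{ij}, \tag{3.5}$$

$$\int_{B_1}\tilde m_{\tilde u(z)}(B_1)\,dz\le|B_1|\,\tau^{s/2}\,\Theta_{ij}. \tag{3.6}$$

Call $(i,j)$ *admissible* if $|\tilde u|\le1$ a.e. in $B_1$. Choose $i_0$ large. By continuity at $x$, choose $j_0\ge i_0$ large with $(i_0,j_0)$ admissible.

Set $i(j_0)=i_0$. Recursively, call $j$ *good* if $\Theta_{i(j),j}\ge j^{-4}$, and *bad* otherwise. Put $i(j+1)=i(j)$ if $j$ is good, and $i(j+1)=i(j)+1$ if $j$ is bad.

All the pairs $(i(j),j)$ are admissible. This is clear after a good step. At a bad step, (3.5) gives $\tilde\nu(B_1)\le1/j\le\varepsilon_0$, so Lemma 2.3 applies.

There are infinitely many good indices. Otherwise $\tau/\lambda$ would eventually be constant, and (3.4) would make every large index good.

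**Step 3: a good index creates a gap.** Let $j$ be large and good. By (P1), $\tilde m_w(B_1)\ge\Theta_{i(j),j}/2$ for $|w|\le cj^{-4}$. Therefore (3.6) gives

$$|\{|\tilde u|\le cj^{-4}\}\cap B_1|\le2\theta^{sj/2}|B_1|. \tag{3.7}$$

Choose an integer $p=O(\log j)$ with $\theta^p\le cj^{-4}$. Suppose that $i(j')=i(j)+p$ for some $j'>j$. By admissibility, $|\tilde u|\le\theta^p$ on $\theta^{j'-j}D_{\theta^p}B_1$. Comparing volumes in (3.7), we get

$$\theta^{\,n(j'-j)+pnd/2}\le2\theta^{sj/2}.$$

Hence $j'-j\ge sj/(2n)-O(\log j)$. With $\kappa=s/(8n)$, the interval $[j,(1+2\kappa)j]$ thus contains only $O(\log j)$ bad indices.

In particular, $[(1+\kappa)j,(1+2\kappa)j]$ contains a good index, and we can iterate. The number of bad indices below $j$ is therefore $O(\log^2j)$. So $i(j)=O(\log^2j)$, and every large $j$ is followed by a good index within distance $O(\log^2j)$. At a good index,

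$$m_v(x+E/2)\ge c\,j^{-4}\lambda^{1+nd/2}\tau^d=\tau^{d+o(1)} .$$

Since $\operatorname{diam}E\le C\tau$, this and (P1) prove (3.1). ∎

**Proof of Theorem B.** We always have $\nu(B_r)\le Cr^d$. The measure $\nu\llcorner J$ is absolutely continuous with respect to $\mathcal H^d\llcorner J$, and $J$ is rectifiable. So $\nu$ has positive $d$-dimensional lower density at $\nu$-a.e. point of $J$.

By the Lipschitz bound in (P1),

$$\nu(B_{2r}(x))\ge c\,r^d\big(r^{-d}m_v(B_r(x))\big)^2 .$$

Let $Z$ be the set of points outside $J$ at which the conclusion fails. Proposition 3.2 shows that $m_v(Z)=0$ whenever $W(v)\ne0$. Integrating in $v$ gives $\nu(Z)=0$. ∎

## 4. Proof of Theorem A

Let $n\le5$. It suffices to prove that the continuity points in $B$ form an $m_v$-null set. Put

$$r_j=2^{-j},\qquad\delta_j=r_j^{s/8},$$

and fix $L\ge1$ such that $\sum_{l>j}\delta_l<L\delta_j$ for all $j$.

**Step 1: test levels.** For each dyadic cube $Q$ of side $r_j$ with $3Q\subset2B$, choose a cutoff $\mathbf 1_{2Q}\le\phi_Q\le\mathbf 1_{3Q}$ with $|\nabla\phi_Q|\le C/r_j$. Set

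$$M_Q(k)=r_j^{-d}\,m_k(\phi_Q).$$

These functions are uniformly Lipschitz. If $M_Q(v)>\delta_j^2$, let $G_Q=(\alpha_Q,\beta_Q)$ be the component of $\{M_Q>\delta_j^2\}$ that contains $v$. Define:

- the *left test levels* $\alpha_Q+L\delta_j$ and $\alpha_Q+2L\delta_j$;
- the *right test levels* $\beta_Q-L\delta_j$ and $\beta_Q-2L\delta_j$.

For any $k$, the Besicovitch maximal inequality shows that

$$\sup_{0<\rho\le r_j/2}\frac{m_k(B_\rho(x))}{m_v(B_\rho(x))}\le j^2\,\frac{m_k(2Q)}{m_v(2Q)} \tag{4.1}$$

for all $x\in Q$ outside a set of $m_v$-measure at most $Cj^{-2}m_v(2Q)$. Sum over the cubes and their four test levels, and apply Borel–Cantelli. For $m_v$-a.e. $x$ and all large $j$, inequality (4.1) holds for the cube $Q_j\ni x$ of side $r_j$ and each of its test levels.

Suppose that some continuity point $x$ with value $v$ has this property and satisfies (3.1) and (3.2). We derive a contradiction. From now on constants may depend on $x$, all indices are large, and we abbreviate the subscript $Q_j$ to $j$.

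By (3.1), $M_j(v)=r_j^{o(1)}$, so $G_j$ is defined. The Lipschitz bound gives

$$v-\alpha_j\ge r_j^{o(1)},\qquad\beta_j-v\ge r_j^{o(1)} . \tag{4.2}$$

On the other hand, continuity at $x$ and (P2) give

$$\alpha_j\to v,\qquad\beta_j\to v. \tag{4.3}$$

**Step 2: the dissipation inside a gap.** By (3.2), $\int_{3Q_j}M_j(u(y))\,dy\le C\delta_j^4r_j^n$. Hence

$$|\{u\in G_j\}\cap3Q_j|\le C\delta_j^2r_j^n .$$

Let $\psi$ be supported in $3Q_{j-1}$ with $|\nabla\psi|\le C/r_j$. For $k\in G_{j-1}$, the sets $\{u>k\}$ and $\{u>v\}$ differ only inside $\{u\in G_{j-1}\}$. So (1.1) gives

$$r_j^{-d}m_k(\psi)=r_j^{-d}m_v(\psi)+\xi\cdot(f(k)-f(v))+O(\delta_j^2)\qquad(k\in\overline{G_{j-1}}), \tag{4.4}$$

where $\xi=-r_j^{-d}\int_{\{u>v\}}\nabla\psi$ is bounded.

**Step 3: breaks produce persistent double zeros.** Call $j$ a *right break* if $\beta_j\le\beta_{j-1}-\delta_j$, and a *left break* if $\alpha_j\ge\alpha_{j-1}+\delta_j$.

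There are infinitely many right breaks. Otherwise (4.3) would give $\beta_j-v\le L\delta_j$, contrary to (4.2). Likewise there are infinitely many left breaks.

Let $j$ be a right break. By (4.2), the interval $[\beta_j-2L\delta_j,\beta_j+\delta_j]$ lies in $\overline{G_{j-1}}$. On this interval, (4.4) gives $M_j=P+O(\delta_j^2)$ with $|P''|\le C$. Since $M_j\ge0$ and $M_j(\beta_j)=\delta_j^2$, we have

$$P(\beta_j\pm\delta_j)\ge-C\delta_j^2,\qquad|P(\beta_j)|\le C\delta_j^2 .$$

It follows that $|P'(\beta_j)|\le C\delta_j$. Thus $M_j\le C\delta_j^2$ at both right test levels. The symmetric statement holds at left breaks.

Fix a smooth radial nonincreasing function $\psi\ge0$, supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Put

$$N_l(k)=r_l^{-d}\int\psi\big((y-x)/r_l\big)\,dm_k(y).$$

By (3.1), $N_l(v)=r_l^{o(1)}$. Write $\psi$ as a superposition of indicator functions of balls, and use (4.1) and (3.1). If $j$ is a right (respectively left) break and $k$ is one of its right (respectively left) test levels, we obtain

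$$N_l(k)\le\delta_j^{7/4}N_l(v)\qquad\text{for all }l\ge j. \tag{4.5}$$

**Step 4: counting zeros.** We claim that large consecutive right breaks $j<l$ satisfy

$$\beta_j-\beta_l\le\delta_j^{1/10}. \tag{4.6}$$

Suppose this fails for arbitrarily large pairs $j<l$. Let $i$ be the last left break before $l$. Then $i\to\infty$ as $l\to\infty$. Consider six nodes:

- the two left test levels of $i$;
- the two right test levels of $j$;
- the two right test levels of $l$.

There is no right break strictly between $j$ and $l$, so $\beta_{l-1}>\beta_j-L\delta_j$. Similarly, $\alpha_{l-1}<\alpha_i+L\delta_i$. Thus all six nodes lie in $G_{l-1}$. Their convex hull $K$ contains $v$, and $|K|\to0$ by (4.3).

Apply (4.4) to $N_l$ and divide by $N_l(v)$. Together with (4.5), this gives a function

$$P(k)=1+\xi\cdot(f(k)-f(v))$$

such that $|P|\le2\delta_h^{7/4}$ at the two nodes belonging to each $h\in\{i,j,l\}$.

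A node belonging to $h$ is at distance $L\delta_h$ from its partner. It is at distance at least $\frac12\delta_h^{1/10}$ from each of the other four nodes. For nodes on opposite sides of $v$, this follows from (4.2). For the two right pairs, it follows from the failure of (4.6).

The Lagrange basis polynomial of such a node is therefore bounded on $K$ by $16\,\delta_h^{-7/5}$. So the polynomial $\Pi$ of degree at most five that interpolates $P$ at the six nodes satisfies

$$\|\Pi\|_{L^\infty(K)}\le C\sum_{h=i,j,l}\delta_h^{7/4-7/5}\longrightarrow0 .$$

The interpolation error satisfies

$$\|P-\Pi\|_{L^\infty(K)}\le C|\xi|\,|K|^6.$$

Since $W(v)\ne0$, one of $P'(v),\dots,P^{(n)}(v)$ has modulus at least $c|\xi|$. Taylor's formula and equivalence of norms on polynomials then give, for small $|K|$,

$$\|P\|_{L^\infty(K)}\ge c|\xi|\,|K|^n .$$

Because $n\le5$, we conclude that $\|P-\Pi\|_{L^\infty(K)}\le C|K|\,\|P\|_{L^\infty(K)}$. Hence

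$$1=P(v)\le\|P\|_{L^\infty(K)}\le2\|\Pi\|_{L^\infty(K)}\longrightarrow0 .$$

This contradiction proves (4.6). It is the only place where the restriction on $d$ is used.

Finally, sum (4.6) over consecutive right breaks and use (4.3). At every large right break we get $\beta_j-v\le C\delta_j^{1/10}$, which contradicts (4.2).

Thus $m_v(\Omega\setminus J)=0$ whenever $W(v)\ne0$. Integration in $v$ gives $\nu(\Omega\setminus J)=0$, and the formula for $\operatorname{div}q(u)$ follows from (1.2) and [DOW]. ∎

## 5. Proof of Theorem C

When $m_k$ may change sign, a shock can be split at a *simple* zero of $k\mapsto m_k$. We will shave small pieces off a shock infinitely often. Its strength will tend to zero while its dissipation survives.

Take $d=2$ first. After rescaling the coordinates, $f(v)=(v,v^2,v^3)$. Any four distinct points of this curve are affinely independent. Let $\Omega=(-1,1)\times\mathbb R^2$.

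### 5.1. Polyhedral solutions

A *polyhedral solution* is a weak solution with values in $(-3,3)$ that is constant on the cells of a finite polyhedral partition of $\Omega$. On a face between values $p<r$, with unit normal $\mathbf n$ pointing towards $r$,

$$m_k=\mathbf 1_{(p,r)}(k)\;\mathbf n\cdot(f(k)-f(p))\;\mathcal H^2 . \tag{5.1}$$

These densities are bounded by an absolute constant. A *patch* is a compact planar polygonal set near which $u$ takes one constant value on each side of the plane.

We modify solutions along *tubes*. Suppose we replace the value $p_i$ by $w_i$ on non-overlapping polyhedra $T_i$. Then $f(u)$ changes by $\sum b_i\mathbf 1_{T_i}$, where $b_i=f(w_i)-f(p_i)$. This field is divergence free, so the result is again a weak solution, provided that:

- each $T_i$ is a piece of a cylinder in direction $b_i$;
- consecutive pieces meet from opposite sides along a common cut parallel to $b_i-b_{i+1}$;
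- the chain starts and ends on $\partial\Omega$.

The *size* of a modification on a set $D$ is the volume of $D$ plus the area of all old and new jump faces in $\overline D$.

**Lemma 5.1.** *Let $S$ be a patch of a polyhedral solution $u$, separating values $p,p'\in[0,1]$. Let $q$ lie strictly between them, and suppose $b=f(q)-f(p)$ is parallel to $S$. Fix a triangular cylinder in direction $b$, with one face (the base) in the plane of $S$ and two faces (the roofs) on the side where $u=p$.*

*For every $\sigma>0$ there is a polyhedral solution obtained from $u$ in two steps:*

1. *Replace $p$ by $q$ on finitely many non-overlapping prisms of height at most $\sigma$, cut from homothetic copies of the cylinder. Their bases lie in $S$ and cover it up to area $\sigma$. Up to an error $\sigma$, the total areas of the bases and of the two kinds of roofs are in the same proportions as for the cylinder.*
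2. *Make further modifications of total size at most $\sigma$.*

*Proof.* Let $\ell$ be the signed distance to the plane of $S$, positive on the side of $p$. Then

$$\nabla\ell\cdot(f(w)-f(p))=c_0(w-p)(w-q)(w-p'),\qquad c_0\ne0.$$

Replacing $u(x)$ by $u(-x)$ if necessary, we assume $c_0>0$. For $w\notin[0,1]$, both $t$ and $\ell$ then increase along

$$e_w=\operatorname{sgn}(w)\,(f(w)-f(p)).$$

Below, the constants in $O(\cdot)$ and $c$ depend only on $p,q,p'$ and the cylinder.

**One row of prisms.** Let $Z=x+[-h,h]\times[-100h,100h]^2$ be a box centred on $S$. Assume that $u$ is the planar shock in $Z$, and that the plane meets $Z$ inside $S$. Choose $w_+\in(2,3)$ above all values of $u$, and $w_-\in(-3,-2)$ below them. Let $\rho=\varepsilon h$ with $\varepsilon$ small, and let $M$ be a large integer.

Place $M^2$ equal prisms side by side over a rectangle centred at $x$, of length $h/2$ along $b$ and of width $\rho$. At the front end, with respect to $b$, cut the row by a plane containing the short side of the rectangle and parallel to $f(w_+)-f(q)$. Continue from the cut with the value $w_+$ in direction $e_{w_+}$. Do the same at the back end with $w_-$. Both joints obey the tube rules, since $f(w_\pm)-f(p)=\pm e_{w_\pm}$.

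The two outgoing bundles have cross-sections of perimeter comparable to $\rho$. Before leading them to $\partial\Omega$, we reduce this perimeter.

**Narrowing a bundle.** Let $w=w_\pm$ and $w'\in\{\frac32\operatorname{sgn}w,\frac74\operatorname{sgn}w\}$. Use coordinates $\alpha e_w+\beta e_{w'}+ze$, where $e$ is a unit vector orthogonal to $e_w$ and $e_{w'}$. A cross-section of the bundle is then a set of pairs $(\beta,z)$.

Let $g>0$ be piecewise affine, possibly discontinuous. Switch to the value $w'$ on a plane $\alpha+\beta=c_1$, and switch back to $w$ on $\alpha+\beta=c_1+g(z)$. Both cuts are parallel to $e_w-e_{w'}$, so the tube rules hold. The cross-section undergoes the shear

$$(\beta,z)\mapsto(\beta+g(z),z).$$

The condition $g>0$ can always be met by adding a constant, which only translates the cross-section.

The two choices of $w'$ give independent shear directions, and linear shears in these directions generate $SL_2(\mathbb R)$. By conjugation, we can perform a piecewise affine shear in any direction, up to a translation, with a bounded number of such moves.

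In suitable affine coordinates, with unit length comparable to $\rho/M^2$, the initial cross-section is

$$\{0<z<M^2,\ 0<y<2\operatorname{dist}(z,\mathbb Z)\}.$$

Apply three shears.

1. The shear $y\mapsto y-\operatorname{dist}(z,\mathbb Z)$ produces, in the coordinates $(z+y,z-y)$, the unit squares with corners $(i,i)$, $0\le i<M^2$.
2. A vertical shear moves these corners to $(i,\lfloor i/M\rfloor)$.
3. A horizontal shear moves them to $(i\bmod M,\lfloor i/M\rfloor)$.

The cross-section is now a single parallelogram of diameter $O(\rho/M)$.

Every intermediate cross-section has diameter and total perimeter $O(\rho)$. We perform the moves above the prisms, in consecutive disjoint slabs of the coordinate $\ell$, each of thickness $O(\rho)$. There are then no self-intersections, and the total size is $O(\rho^2)$.

The additive constants in the shears can be chosen independently of $M$. One edge of the final tube then lies on a line independent of $M$. By varying these constants, we can choose that line freely in a small open family of parallel lines.

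**Reaching the boundary.** Continue the narrow tube, with value $w$, along the flow of

$$V=\operatorname{sgn}(w)\,(f(w)-f(u)).$$

This field has positive time component, and its normal component is continuous across the faces of $u$. So crossing a face obeys the tube rules.

Almost every flow line reaches $t=1$ after finitely many transversal crossings and meets no edge. To see this, start from a small horizontal section. The starting points whose lines reach an edge in finitely many steps form a countable union of segments. The successive crossing maps preserve flux and have disjoint images, while the faces in a bounded region carry finite total flux. So the lines with infinitely many crossings also form a null set.

Choose such a line for each end of the row. We can choose the two lines disjoint, since meeting a given polygonal line is also a null condition. For large $M$, the tubes around them are disjoint and polyhedral, and their size tends to zero as $M\to\infty$.

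Inside $Z$, the two branches stay within $O(\rho)$ of two rays. These rays are at distance at least $ch$ from each other, because $b,e_{w_+},e_{w_-}$ are independent. For small $\varepsilon$, the branches are therefore disjoint and leave $Z$ through its top.

We have covered an area $\varepsilon h^2/2$ of $S$, at the price of a further modification of size $O(\varepsilon^2h^2)$. That modification meets an arbitrarily small area of old faces. Nothing has changed outside $Z$ at times earlier than its top.

**Exhaustion.** For small $h$, the patch $S$ carries at least $c\,\mathcal H^2(S)/h^2$ disjoint boxes of the above kind whose time intervals are equal or disjoint. Treat them in order of decreasing time, so that no tube enters an untreated box. This covers a fraction at least $c\varepsilon$ of $S$.

After discarding an arbitrarily small area, the remainder is again a patch. Finitely many repetitions cover $S$ up to area $\sigma$. The further modifications have total size $O(\varepsilon)\mathcal H^2(S)$, which is less than $\sigma$ for small $\varepsilon$. The errors in the roof areas come from the oblique end cuts and tend to zero as $M\to\infty$. ∎

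### 5.2. The iteration

Let $S$ be a patch between values $p<r$. Let $N_S$ be its area times its unit normal pointing towards $r$. Its *profile* is

$$P_S(k)=N_S\cdot(f(k)-f(p))=(k-p)(r-k)\,l(k),$$

where $l$ is affine. For $0<\gamma\le\frac1{10}$, say that $S$ has *type $\gamma$* if $l$ is a positive multiple of

$$k-p-\gamma(r-p)\qquad\text{or}\qquad r-\gamma(r-p)-k .$$

For such a patch, direct integration gives

$$\int_p^rP_S^-\le3\gamma^3\int_p^rP_S^+,\qquad\sup_{[p,r]}P_S^-\le\frac{4\gamma^2}{r-p}\int_p^rP_S^+ . \tag{5.2}$$

The zero $q$ of $l$ divides $[p,r]$ into two intervals. Let $[p',r']$ be the longer one, on which $P_S\ge0$. It has length $(1-\gamma)(r-p)$, and

$$P_S=(k-p')(r'-k)\,\tilde l(k)$$

with $\tilde l$ affine and positive on $[p',r']$.

For any $\gamma'\in(0,\frac1{10}]$, the function $\tilde l$ is a combination, with positive coefficients, of the two affine functions of type $\gamma'$ for $[p',r']$. This gives a decomposition $N_S=N_1+N_2$ into independent vectors orthogonal to $f(r')-f(p')$.

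Hence there is a triangular cylinder whose base and roofs have area-weighted normals proportional to $N_S$, $N_1$ and $N_2$. Apply Lemma 5.1 with this cylinder, on the side of $S$ where $u$ equals the endpoint of $[p',r']$ other than $q$.

The roofs separate $p'$ from $r'$ and have type $\gamma'$. Up to arbitrarily small errors, their profiles add up to $P_S$. By (5.1), the bases retain the negative part of the production on $S$ and none of its positive part.

Put

$$\gamma_j=\frac1{2j+10},\qquad\lambda_0=1,\qquad\lambda_{j+1}=(1-\gamma_j)\lambda_j .$$

Then $\lambda_j\asymp(j+1)^{-1/2}$ and $\sum\gamma_j^2/\lambda_j<\infty$.

Start with a planar shock $u_0$ between $0$ and $1$, and one patch of type $\gamma_0$ on it. Inductively, we obtain polyhedral solutions $u_j$ and finite families $\mathcal A_j$ of disjoint patches of type $\gamma_j$ with jump $\lambda_j$, as follows.

Apply the above operation successively to the patches in $\mathcal A_j$, discarding the small parts hit by tubes. Let $\mathcal A_{j+1}$ consist of the new roofs, slightly shrunk and with such parts removed. At step $j$, make all area errors, the sizes of the further modifications, and $\|u_{j+1}-u_j\|_{L^1}$ smaller in total than $\sigma2^{-j}$.

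The prisms can be arbitrarily thin. So we can choose disjoint compact neighbourhoods $U_S\subset\Omega$ of the patches $S\in\mathcal A_j$, with the neighbourhood of each new patch contained in that of its parent.

Let $m^j=m_k^j\,dk$ be the measure on $\Omega\times\mathbb R$ associated with $u_j$. Let $A^j$ and $R^j$ be the positive and negative parts of its restriction to the patches of $\mathcal A_j$. Put $B^j=m^j-A^j$. By construction,

$$\|A^{j+1}\|-\|R^{j+1}\|=\|A^j\|+O(\sigma2^{-j}),\qquad\sup_k\|B_k^{j+1}-B_k^j+R_k^{j+1}\|=O(\sigma2^{-j}).$$

By (5.2),

$$\|R^j\|\le3\gamma_j^3\|A^j\|,\qquad\sup_k\|R_k^j\|\le4\gamma_j^2\lambda_j^{-1}\|A^j\| .$$

For small $\sigma$, these estimates have three consequences:

- the masses $\|A^j\|$ stay between two positive constants;
- $B^j$ converges locally in total variation to a measure $B$;
- the negative parts of $m_k^j$ are locally bounded, uniformly in $j$ and $k$.

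Testing (1.1) with a cutoff then bounds the positive parts of $m_k^j$ as well. Thus $u=\lim u_j$ is a bounded weak solution whose measures $m_k$ are locally finite, uniformly in $k$. In particular, it is a finite-entropy solution. Moreover,

$$m:=m_k\,dk=A+B,$$

where $A\ge0$ is the weak limit of $A^j$, and $A\neq0$.

### 5.3. The measure $A$ is not carried by shocks

Let $p_S<r_S$ be the two values at a patch $S$. The measure $A$ is supported on the compact set

$$K=\bigcap_j\bigcup_{S\in\mathcal A_j}U_S\times[p_S,r_S].$$

The $U_S$ in each generation are disjoint, and $\lambda_j\to0$. So the sections $K_k=\{x:(x,k)\in K\}$ are pairwise disjoint.

Let $\Sigma$ be a Borel set of $\sigma$-finite $\mathcal H^d$ measure. Then $\mathcal H^d(\Sigma\cap K_k)=0$ for all but countably many $k$. A measure that is the divergence of a bounded field vanishes on $\mathcal H^d$-null sets [CF; CTZ, §2]. Therefore

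$$|m|\big(K\cap(\Sigma\times\mathbb R)\big)=\int|m_k|(\Sigma\cap K_k)\,dk=0 .$$

The measure $B$ is absolutely continuous with respect to $(\mathcal H^d\llcorner\Sigma_0)\otimes dk$, where $\Sigma_0$ is the countable union of all faces of all the $u_j$. The same counting argument gives $|B|(K)=0$. Hence $A=m\llcorner K$, and $A(\Sigma\times\mathbb R)=0$.

Let $\eta''>0$. By (1.2), $-\operatorname{div}q(u)$ is the sum of the projections of $\eta''B$ and $\eta''A$ onto $\Omega$. The first is carried by $\Sigma_0$. The second is nonzero and vanishes on every set of $\sigma$-finite $\mathcal H^d$ measure. This proves Theorem C for $d=2$.

For $d>2$, take the same solution, independent of the remaining variables. The argument of this subsection applies to $K\times\mathbb R^{d-2}$ and $\Sigma_0\times\mathbb R^{d-2}$. ∎
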